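\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain} \newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark} \newtheorem{remark}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\renewcommand{\S}{{\mathbb S}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\eps}{\varepsilon}
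\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Observability on compact symmetric spaces]{Observability of the Schr\"odinger equation on compact symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact Riemannian symmetric space. It is proved that the
Schr\"odinger equation on $M$ is observable through a continuous weight
$a\geq0$, in any positive time, if and only if $a$ does not vanish identically
on any maximal flat. This contains the known answers for tori and spheres and
covers all compact Lie groups and products of spheres. Moreover, the supports
of quantum limits are exactly the non-empty closed unions of maximal flats, and
Bourgain's absolute continuity theorem is extended from tori to $M$.
\end{abstract}
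\keywords{Schr\"odinger equation, observability, quantum limits, symmetric space}
\subjclass[2020]{35Q41 (Primary); 93B07, 58J51, 43A85 (Secondary)}
\maketitle

\section{Introduction}\label{sect:intro}
Lebeau \cite{L92} related the control of the Schr\"odinger equation on a
compact manifold $M$ to the geodesic flow. Given a continuous function
$a\geq0$ on $M$ and $T>0$, the question is whether the observability estimate
\begin{equation}\label{eq:obs}
\|u\|_{L^2(M)}^2\leq C\int_0^T\int_M a(x)\,|e^{it\Delta}u(x)|^2\,dx\,dt
\end{equation}
holds for all $u\in L^2(M)$. By duality, this is equivalent to exact
controllability with controls of the form $\sqrt a\,g$, where
$g\in L^2([0,T]\times M)$. Lebeau showed that \eqref{eq:obs} is true if every
geodesic enters $\{a>0\}$. His condition is not necessary in general, and it
is an open problem to describe the weights for which \eqref{eq:obs} holds on a
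given manifold.

\medskip

The answer is known in a few geometries. On spheres, and more generally on
Zoll manifolds, Lebeau's condition is necessary, see Maci\`a \cite{M11}. On
flat tori every $a\not\equiv0$ is admissible. This goes back to Jaffard
\cite{J90} and Komornik \cite{K92} and has been extended to equations with
potentials \cite{AM14,BBZ13}. Every $a\not\equiv0$ is also admissible on
negatively curved surfaces \cite{DJN22}. For the disk see \cite{ALM16}, and for
integrable systems in action-angle coordinates see \cite{AFM15}.

\medskip

Tori and spheres are the extreme cases among compact symmetric spaces. In
between lie the products of spheres, the compact Lie groups of higher rank and
the Grassmannians. Strichartz estimates on such spaces have been studied in
\cite{HS15,Z21}. To our knowledge, the observability problem has remained
open for all symmetric spaces of rank at least two which are not flat, even
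for $\S\times\S^2$. We solve it here.

Let $M$ be a compact connected Riemannian symmetric space of rank $r$. A
\emph{flat} is a connected, complete, flat, totally geodesic submanifold of the
maximal dimension $r$. Every flat is a torus. On a sphere the flats are the
great circles, and a torus is its own only flat. On a Lie group with a
bi-invariant metric they are the two-sided translates of a maximal torus.

\begin{theorem}\label{thm:main}
For a continuous function $a\geq0$ on $M$ the following are equivalent:
\begin{enumerate}
\item[(i)] There is no flat on which $a$ vanishes identically.
\item[(ii)] For every $T>0$ the estimate \eqref{eq:obs} holds.
\item[(iii)] For some $T>0$ the estimate \eqref{eq:obs} holds.
\item[(iv)] $\|u\|_{L^2}^2\ls\int_M a|u|^2$ uniformly for all eigenfunctions $u$ of $\Delta$.
\end{enumerate}
\end{theorem}

In particular, the equation is exactly controllable in any time from every
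open set which meets all flats, and not from an open set whose closure misses
a flat. No rationality assumption is imposed on the metric. If $r\geq2$,
condition (i) is strictly weaker than Lebeau's, as the complement of a thin tube
around a closed geodesic shows. We do not treat potentials or merely
measurable weights.

Theorem~\ref{thm:main} follows from a description of the weak limits of
\[
\sA(u):=\frac1T\int_0^T|e^{it\Delta}u|^2\,dt .
\]
For sequences of eigenfunctions these are the quantum limits, projected to $M$.

\begin{theorem}\label{thm:limits}
Let $T>0$ and $\|u_n\|_{L^2}=1$, and let $\sA(u_n)\,dx$ converge weakly to $\nu$.
\begin{enumerate}
\item[(a)] If a Borel set $B$ meets every flat in a set of $r$-dimensional
measure zero, then $\nu(B)=0$.
\item[(b)] The support of $\nu$ is a union of flats.
\end{enumerate}
Conversely, every non-empty closed union of flats is the support of such a
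limit $\nu$, and the $u_n$ can be chosen to be eigenfunctions.
\end{theorem}

For eigenfunctions on tori, (a) is due to Bourgain, see \cite{J97}, and for
solutions see \cite{AM14}. On spheres the quantum limits were determined by
Jakobson--Zelditch \cite{JZ99}. By (a), no closed geodesic carries mass when
$r\geq2$.

We also obtain a nonlinear consequence. For control of the cubic equation on
the same manifold under Lebeau's condition, see Laurent \cite{L10}.

\begin{coro}\label{coro:nls}
Let $0<T\leq1$, and let $\Omega\subset\S\times\S^2$ be an open set whose
projection to $\S^2$ meets every great circle. For all sufficiently small
$u_0,u_1\in H^1(\S\times\S^2)$ there are $g\in C([0,T],H^1)$, supported in
$[0,T]\times\Omega$, and a mild solution $u\in C([0,T],H^1)$ of the
energy-critical equation
\[
i\partial_tu+\Delta u=\pm|u|^4u+g,\qquad u(0)=u_0,\quad u(T)=u_1 .
\]
\end{coro}

The method is taken from the proof of the tri-linear estimate of Herr--Strunk
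\cite[Lemma~2.3 and Proposition~2.6]{HS15}. They estimate each eigenspace of
$\S^2$ separately. They then regard the sum over the eigenspaces as a free
solution on a flat torus, by introducing an auxiliary variable dual to the
degree. This variable is removed with Sobolev's embedding, which yields upper
bounds. We show that the scheme also yields lower bounds, if one introduces $r$
auxiliary variables, symmetrizes over the Weyl group, and removes them by
finite speed of propagation. For a single variable this is related to the
transmutation method \cite{Mi05}.

The result, Proposition~\ref{prop:key}, reduces \eqref{eq:obs} to joint
eigenfunctions of the invariant differential operators. Their limits are
determined in Proposition~\ref{prop:joint} by a variant of the coherent state
calculus, cp.\ \cite{S80}. The difficulty there is that the spectral parameter
may stay close to a wall of the Weyl chamber.

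\medskip

After fixing notation below, we prove the reduction to joint eigenfunctions in
Section~\ref{sect:free}. Section~\ref{sect:limits} deals with limit measures
and contains the positive results. The converse statements are proved in
Section~\ref{sect:nec}.

\subsection*{Notation}
The space $M$ has a finite Riemannian covering $U/K$, where $U$ is the product
of a torus and a simply connected compact group, $K$ is connected, and the deck
transformations commute with $U$, see \cite[Section~8.3]{W11}. Solutions lift
to the covering, and flats are mapped onto flats. Hence we may assume $M=U/K$,
except in Section~\ref{sect:nec}, where we return to this point. The volumes of
$U$ and $M$ are normalized to one, $o=eK$, and $(hu)(x)=u(h^{-1}x)$ for $h\in U$.

Let $\fu=\fk\oplus\fp$ be the Cartan decomposition, equipped with an invariant
inner product which induces the metric. Let $\fa\subset\fp$ and
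$\fa\subset\ft\subset\fu$ be maximal abelian subspaces. The flats are the sets
$hF$, where $h\in U$ and $F=\exp(\fa)o$. We regard roots and weights as elements
of $\ft$, so that $v$ has weight $\eta$ if $Hv=i\la\eta,H\ra v$ for all
$H\in\ft$. Positive roots are chosen such that the closed positive chamber of
$\fa$ lies in that of $\ft$. We write $W$ for the Weyl group of the restricted
roots, and $\rho$ for half the sum of the positive restricted roots, counted
with multiplicity. We use the following classical facts, see
\cite[Chapters II, IV and V]{H84}.

\smallskip
\noindent(S1) $L^2(M)=\bigoplus_{\lambda\in\Lambda_+}\sH_\lambda$, where $\sH_\lambda$ is
irreducible with highest weight $\lambda\in\fa$ and consists of real-analytic
functions. Here
\[
\Lambda_+=\Lambda_0+\N_0\varpi_1+\dots+\N_0\varpi_q ,
\]
where $\Lambda_0$ is the character lattice of the torus factor and the
$\varpi_j$ are the fundamental spherical weights. We write $\Pi_\lambda$ for the
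orthogonal projector onto $\sH_\lambda$ and $d_\lambda=\dim\sH_\lambda$. The vectors
$w(\lambda+\rho)$, with $w\in W$ and $\lambda\in\Lambda_+$, are pairwise distinct and
lie in a lattice $\Gamma\subset\fa$.

\smallskip
\noindent(S2) For each $W$-invariant polynomial $p$ on $\fa$ there is a
differential operator $D_p$ which equals $p(\lambda+\rho)$ on every $\sH_\lambda$.
Moreover, $|\rho|^2-\Delta=|\lambda+\rho|^2$ on $\sH_\lambda$.

\smallskip
\noindent(S3) There is a unique highest weight vector $f_\lambda\in\sH_\lambda$
with $f_\lambda(o)=1$, and $f_\lambda f_\mu=f_{\lambda+\mu}$. By Schur orthogonality,
$\|f_\lambda\|_{L^2}^{-2}=d_\lambda\,\mathbf c(\lambda+\rho)$, where $\mathbf c$ is
Harish-Chandra's function. By the formulas of Weyl and Gindikin--Karpelevich,
this is a product over the positive restricted roots $\alpha$ of functions of
$\la\lambda,\alpha\ra$, each asymptotic to a constant times a power. Hence
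\begin{equation}\label{eq:ratio}
\|f_{\lambda+\varpi_j}\|_{L^2}/\|f_\lambda\|_{L^2}\to1
\end{equation}
as the $\varpi_j$-coordinate of $\lambda$ tends to infinity, uniformly in the
other coordinates.

\smallskip
\noindent(S4) Finite sums of elements of the $\sH_\lambda$ are called
$U$-finite. They form a dense subalgebra of $C(M)$. If $a$ is $U$-finite, then
$\Pi_{\lambda'}a\Pi_\lambda=0$ for $|\lambda-\lambda'|>C_a$, because the highest
weights in a tensor product with $\sH_\lambda$ differ from $\lambda$ by weights of
the other factor.

\section{The lower bound for free solutions}\label{sect:free}

We begin with exponential sums. The \emph{gap} of a set in $\R^n$ is the
infimum of the distances between distinct points, and it is $\infty$ for a
single point. The following form of Ingham's inequality goes back to Kahane.

\begin{lemma}[{\cite{K62}, \cite[Chapter~8]{KL05}}]\label{lem:kahane}
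There is a constant $C_n$ with the following property. Let $X\subset\R^n$ have
positive gap and be partitioned into finitely many sets with gaps
$\gamma_1,\dots,\gamma_m$. Then, for every ball $B$ of radius greater than
$C_n\sum_j\gamma_j^{-1}$, and uniformly for finitely supported coefficients,
\[
\sum_{\xi\in X}|c_\xi|^2\ls\int_B\Bigl|\sum_{\xi\in X}c_\xi e^{i\la\xi,y\ra}\Bigr|^2dy .
\]
\end{lemma}

For $\xi\in\Gamma$ we call $(\xi,|\xi|^2)$ the lift of $\xi$. For
$S\subset\Gamma$ and $R\geq1$, let $S_R$ be the set of those points of $S$ whose
lift is at distance less than $R$ from the lift of another point of $S$. We say
that $S$ has \emph{level} $j$ if its orthogonal projection to some
$j$-dimensional subspace spanned by vectors of $\Gamma$ is bounded. Every set
has level $0$, sets of level $r$ are finite, and the level is inherited by
subsets. The next lemma is the counting argument behind the results on tori
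\cite{J90,K92,J97}. We include the proof since our lattice is arbitrary.

\begin{lemma}\label{lem:level}
Every set of level $j<r$ is a finite disjoint union of sets $S$ with the following
property: For each $R$, the set $S_R$ is a finite disjoint union of sets of level $j+1$.
\end{lemma}
\begin{proof}
Let $V$ be the subspace in the definition of the level. If two points of the
given set differ by a vector in $V$, then this vector is the difference of their
projections. It is therefore a bounded element of $\Gamma$. Hence each coset of
$V$ contains boundedly many points of the set, and we can split it into finitely
many sets $S$ which meet each coset at most once.

If $\xi\in S_R$, there is $\eta\in\Gamma\setminus V$ with $|\eta|<R$ and
$\bigl|2\la\xi,\eta\ra+|\eta|^2\bigr|<R$. There are finitely many such $\eta$. The
points $\xi\in S$ belonging to a given $\eta$ have bounded projection to
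$V+\R\eta$.
\end{proof}

\begin{coro}[cp.\ \cite{J90,K92}]\label{coro:torus}
For all $T,\eps>0$, and uniformly for finitely supported coefficients,
\[
\sum_{\xi\in\Gamma}|c_\xi|^2\ls\int_0^T\int_{|s|<\eps}
\Bigl|\sum_{\xi\in\Gamma}c_\xi e^{-it|\xi|^2}e^{i\la\xi,s\ra}\Bigr|^2ds\,dt .
\]
\end{coro}
\begin{proof}
Call a set thin if its lift has finite partitions with $\sum_j\gamma_j^{-1}$
arbitrarily small. Finite sets and finite unions of thin sets are thin.
Suppose that all sets of level $j+1$ are thin, and let $S$ be as in
Lemma~\ref{lem:level}. Then $S_R$ is thin and the lift of $S\setminus S_R$ has
gap at least $R$. Since $R$ is arbitrary, $S$ is thin. By downward induction
$\Gamma$ is thin, and Lemma~\ref{lem:kahane} applies.
\end{proof}

Now we introduce the auxiliary variable. For $s\in\fa$ let
\[
\sC_s:=\sum_{\lambda\in\Lambda_+}\Bigl(\sum_{w\in W}e^{i\la w(\lambda+\rho),s\ra}\Bigr)\Pi_\lambda .
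\]
Clearly $\|\sC_s\|_{L^2\to L^2}\leq|W|$. On $\S^2$ this is the wave propagator
$2\cos\bigl(s\sqrt{1/4-\Delta}\bigr)$. The following lemma is a version of the
local Paley--Wiener theorem of \'Olafsson--Schlichtkrull \cite{OS08}. We give a
direct proof.

\begin{lemma}\label{lem:speed}
If $u\in C^\infty(M)$ vanishes on the ball $B(x,R)$, then $\sC_su(x)=0$ for $|s|<R$.
\end{lemma}
\begin{proof}
Let $\beta$ be a smooth radial function with compact support in $\{|s|<R\}$.
Then $\int\beta(s)e^{i\la\xi,s\ra}ds=g_0(|\xi|)$, where $g_0$ is an even
Schwartz function on $\R$ whose Fourier transform is supported in $(-R,R)$. By
the Paley--Wiener theorem on $\R$, the functions $g_{j+1}(z):=g_j'(z)/z$ have
the same properties. Since $\nabla_\xi g_j(|\xi|)=\xi\,g_{j+1}(|\xi|)$, we obtain for
every polynomial $p$ a finite expansion
\[
\int_\fa p(s)\beta(s)\sum_{w\in W}e^{i\la w\xi,s\ra}\,ds=\sum_jp_j(\xi)g_j(|\xi|)
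\]
with $W$-invariant polynomials $p_j$. By (S2),
\[
\int_\fa p(s)\beta(s)\,\sC_su\,ds=\sum_jg_j\bigl(\sqrt{|\rho|^2-\Delta}\bigr)D_{p_j}u .
\]
Each $D_{p_j}u$ vanishes on $B(x,R)$. Each $g_j(\sqrt{|\rho|^2-\Delta})$ is a
superposition of the Klein--Gordon propagators
$\cos(\tau\sqrt{|\rho|^2-\Delta})$ with $|\tau|<R$, which have unit speed of
propagation. So the right hand side vanishes at $x$. The function
$s\mapsto\beta(s)\sC_su(x)$ is continuous, compactly supported and orthogonal to
all polynomials. Hence it is zero.
\end{proof}

\begin{prop}\label{prop:key}
Let $\Omega',\Omega\subset M$ be open with $\overline{\Omega'}\subset\Omega$, and let
$T>0$. Then, for all $u\in L^2(M)$,
\[
\sum_{\lambda\in\Lambda_+}\|\Pi_\lambda u\|_{L^2(\Omega')}^2
\ls\int_0^T\|e^{it\Delta}u\|_{L^2(\Omega)}^2\,dt .
\]
\end{prop}
\begin{proof}
We may assume that $u$ is $U$-finite. Choose $\eps>0$ such that the
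$2\eps$-neighborhood of $\Omega'$ lies in $\Omega$. For fixed $x$,
\[
\sC_se^{it\Delta}u(x)=e^{it|\rho|^2}\sum_{\lambda\in\Lambda_+}\sum_{w\in W}
e^{-it|w(\lambda+\rho)|^2}e^{i\la w(\lambda+\rho),s\ra}\,\Pi_\lambda u(x).
\]
Up to the factor $e^{it|\rho|^2}$, this is a free solution on a flat torus in the
variables $(t,s)$. Its frequencies are distinct by (S1). We apply
Corollary~\ref{coro:torus} and integrate over $x\in\Omega'$ to get
\[
\sum_{\lambda\in\Lambda_+}\|\Pi_\lambda u\|_{L^2(\Omega')}^2
\ls\int_0^T\int_{|s|<\eps}\|\sC_se^{it\Delta}u\|_{L^2(\Omega')}^2\,ds\,dt .
\]
By Lemma~\ref{lem:speed} and approximation, $\sC_sv=\sC_s(\mathbf 1_\Omega v)$ on
$\Omega'$ for all $v\in L^2(M)$ and $|s|<\eps$. Therefore
$\|\sC_sv\|_{L^2(\Omega')}\leq|W|\,\|v\|_{L^2(\Omega)}$, and the claim follows.
\end{proof}

\section{Joint eigenfunctions and limit measures}\label{sect:limits}

For $\tau\in\Lambda_+$ let $L_\tau\subset U$ be the centralizer of $\tau\in\fa$. It is
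connected and contains $\exp\ft$, and its roots are the roots orthogonal to $\tau$.
Given $J\subset\{1,\dots,q\}$, we put
\[
\sigma=\sum_{j\in J}\varpi_j,\qquad L=L_\sigma,\qquad Y=Lo .
\]
Then $Y$ is a compact connected real-analytic submanifold which contains $F$.
Its $L$-invariant probability measure $m_Y$ is the average of the translates of
the uniform measure $m_F$ on $F$,
\begin{equation}\label{eq:average}
m_Y=\int_Ll_*m_F\,dl .
\end{equation}
If $J=\{1,\dots,q\}$, then the Lie algebra of $L$ is the sum of $\fa$ and its
centralizer in $\fk$, so $Y=F$. If $J=\emptyset$, then $Y=M$.

We first locate the highest weight functions, which are the higher rank
analogues of Gaussian beams, cp.\ \cite{C88,Ma16}.

\begin{lemma}\label{lem:beam}
For $\tau\in\Lambda_+$ we have $|f_\tau|\leq1$, with equality exactly on $L_\tau o$.
Moreover, let $\tau_n\in\Lambda_0+\sum_{j\in J}\N_0\varpi_j$, and suppose that the
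$\varpi_j$-coordinate of $\tau_n$ tends to infinity for every $j\in J$. Then $L$ acts
on $b_n:=f_{\tau_n}/\|f_{\tau_n}\|_{L^2}$ by a character, and $|b_n|^2dx\to m_Y$ weakly.
\end{lemma}
\begin{proof}
The weight $\tau$ is orthogonal to the roots of $L_\tau$. So $L_\tau$ acts on $f_\tau$
by a character, and $|f_\tau|=1$ on $L_\tau o$.

Let $x=go$ be a maximum point of $|f_\tau|$. Consider the linear functional
$\ell(X)=(Xf_\tau)(x)/f_\tau(x)$ on $\fu_\C$. It vanishes on the positive root
spaces. It is purely imaginary on $\fu$ since $x$ is a maximum point, so it
also vanishes on the negative root spaces. Hence $\ell(X)=i\la\tau,X\ra$ for all
$X\in\fu$. As $\ell$ vanishes on the isotropy algebra $\Ad(g)\fk$, we have
$\Ad(g^{-1})\tau\in\fp$. Choose $k\in K$ such that $\Ad(gk)^{-1}\tau$ lies in the closed
positive chamber of $\fa$. An adjoint orbit meets the closed positive chamber of
$\ft$ only once. Thus $gk\in L_\tau$, i.e.\ $x\in L_\tau o$, and the first claim follows.

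The roots of $L$ are orthogonal to each $\varpi_j$ with $j\in J$, and hence to $\tau_n$.
So $L$ acts on $b_n$ by a character, and each weak limit point $m$ of $|b_n|^2dx$ is
$L$-invariant. By (S3) and \eqref{eq:ratio}, $\int|f_{\varpi_j}|^2dm=1$ for $j\in J$. Since
$|f_{\varpi_j}|\leq1$, the measure $m$ is supported in $\{|f_\sigma|=1\}=Y$. Therefore
$m=m_Y$.
\end{proof}

Every sequence in $\Lambda_+$ has a subsequence of the form
\begin{equation}\label{eq:seq}
\lambda_n=\mu+\tau_n,\qquad \mu\in\sum_{j\notin J}\N_0\varpi_j\ \text{fixed},
\end{equation}
with some $J$ and with $\tau_n$ as in Lemma~\ref{lem:beam}. Let $\sE\subset\sH_\mu$ be the
span of $Lf_\mu$. It is an irreducible $L$-module. Restriction to $Y$ is
$L$-equivariant and $f_\mu(o)=1$, so restriction is injective on $\sE$. Let
\[
\sK=\bigl\{h_*(|\phi|^2m_Y):\ h\in U,\ \phi\in\sE,\ \|\phi\|_{L^2(m_Y)}=1\bigr\}.
\]
This is a weakly compact set of probability measures on $M$.

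\begin{prop}\label{prop:joint}
Let $\lambda_n$ be as in \eqref{eq:seq} and $u_n\in\sH_{\lambda_n}$ with $\|u_n\|_{L^2}=1$.
Then every weak limit point of $|u_n|^2dx$ lies in the closed convex hull of $\sK$.
\end{prop}
\begin{proof}
By (S3) and Lemma~\ref{lem:beam}, the space $\sV_n:=b_n\sE$ is the span of
$Lf_{\lambda_n}$, so $\sV_n\subset\sH_{\lambda_n}$. Let $P_n$ be the orthogonal projector
onto $\sV_n$.

\emph{Step 1.} We claim that for every $U$-finite function $\psi$
\begin{equation}\label{eq:top}
\|(\Pi_{\lambda_n}-P_n)(\psi b_n)\|_{L^2}\to0 .
\end{equation}
We may assume that $\psi$ is a weight vector. Then $z_n:=\Pi_{\lambda_n}(\psi b_n)$ has
weight $\lambda_n-\kappa$, with $\kappa$ independent of $n$. The corresponding weight space
is spanned by the vectors $E_{-\alpha_1}\cdots E_{-\alpha_k}f_{\lambda_n}$, where the
$\alpha_i$ are positive roots with sum $\kappa$ and the $E_\alpha$ are root vectors. If
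$\kappa$ is not a sum of positive roots, then $z_n=0$. If $\la\kappa,\sigma\ra=0$, then all
$\alpha_i$ are roots of $L$, and $z_n\in\sV_n$.

In the remaining case $\la\kappa,\varpi_j\ra\geq0$ for all $j$, with strict inequality
for some $j\in J$. Hence $\la\lambda_n,\kappa\ra\to\infty$. Let $\widetilde\rho$ be half the
sum of the positive roots of $\fu$. With the usual normalization of the $E_\alpha$,
the Casimir operator gives
\[
\bigl(|\lambda_n+\widetilde\rho|^2-|\lambda_n-\kappa+\widetilde\rho|^2\bigr)\|z_n\|_{L^2}^2
=2\sum_{\alpha>0}\|E_\alpha z_n\|_{L^2}^2 .
\]
The factor on the left is $2\la\lambda_n,\kappa\ra+O(1)$. Since $E_\alpha b_n=0$, we have
$E_\alpha z_n=\Pi_{\lambda_n}\bigl((E_\alpha\psi)b_n\bigr)$, so the right hand side is
bounded. Thus $z_n\to0$, and \eqref{eq:top} follows.

\emph{Step 2.} Let $\phi_1,\dots,\phi_e$ be a basis of $\sE$ which is orthonormal in
$L^2(m_Y)$. The inner product of $L^2(|b_n|^2dx)$ on $\sE$ is $L$-invariant. By Schur's
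lemma it is $\gamma_n$ times that of $L^2(m_Y)$, and $\gamma_n\to1$ by
Lemma~\ref{lem:beam}. So the functions $v_k:=\gamma_n^{-1/2}\phi_kb_n$ form an
orthonormal basis of $\sV_n$. Here and below we often suppress the index $n$.

Schur orthogonality states that for $v\in\sH_{\lambda_n}$
\begin{equation}\label{eq:schur}
\begin{aligned}
d_{\lambda_n}\int_U\la u_n,hv\ra\,hv\,dh&=\|v\|_{L^2}^2\,u_n,\\
d_{\lambda_n}\int_U|\la u_n,hv\ra|^2\,dh&=\|v\|_{L^2}^2 .
\end{aligned}
\end{equation}
Put $c_k(h)=(d_{\lambda_n}/e)^{1/2}\la u_n,hv_k\ra$, so that $\sum_k\int_U|c_k|^2dh=1$. Let $a$
be $U$-finite and $a_h(x)=a(hx)$. The first identity in \eqref{eq:schur} yields
\begin{equation}\label{eq:expand}
\int_Ma|u_n|^2\,dx=\frac{d_{\lambda_n}}{e}\sum_{k=1}^e\int_U\la u_n,hv_k\ra\,
\bigl\la h\,\Pi_{\lambda_n}(a_hv_k),u_n\bigr\ra\,dh .
\end{equation}

\emph{Step 3.} We write $a_h=\sum_j\theta_j(h)\psi_j$, with finitely many $U$-finite
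functions $\psi_j$ and bounded functions $\theta_j$. We replace $\Pi_{\lambda_n}$ by $P_n$
in \eqref{eq:expand}. By Cauchy--Schwarz and the second identity in \eqref{eq:schur},
the error is bounded by a constant times
\[
\sum_{j,k}\|(\Pi_{\lambda_n}-P_n)(\psi_jv_k)\|_{L^2},
\]
which tends to zero by \eqref{eq:top}. Therefore
\[
\int_Ma|u_n|^2\,dx=\sum_{k,l}\int_Uc_k(h)\overline{c_l(h)}\,\la a_hv_k,v_l\ra\,dh+o(1).
\]
By Lemma~\ref{lem:beam}, $\la a_hv_k,v_l\ra\to\int_Ya_h\phi_k\overline{\phi_l}\,dm_Y$, uniformly
in $h$. With $\phi_{n,h}:=\sum_kc_k(h)\phi_k\in\sE$ we arrive at
\[
\int_Ma|u_n|^2\,dx=\int_U\int_Ya(hy)\,|\phi_{n,h}(y)|^2\,dm_Y(y)\,dh+o(1).
\]
Since $\int_U\|\phi_{n,h}\|_{L^2(m_Y)}^2dh=1$, the double integral is the integral of $a$
against an average of measures in $\sK$. This average does not depend on $a$, and
the $U$-finite functions are dense in $C(M)$. The claim follows.
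\end{proof}

Let us call a probability measure \emph{saturated} if it has the properties
(a) and (b) of Theorem~\ref{thm:limits}.

\begin{coro}\label{coro:diag}
If $\|u_n\|_{L^2}=1$, then every weak limit point of $\sum_\lambda|\Pi_\lambda u_n|^2dx$ is
saturated.
\end{coro}
\begin{proof}
First we show that the closed convex hull of a weakly compact set of saturated
measures consists of saturated measures. An element of the hull has the form
$\nu=\int m\,d\pi(m)$, with a probability measure $\pi$ on the compact set.
Property (a) is immediate. For (b), let $Z=\supp\nu$ and let $Z'$ be the union of the
flats contained in $Z$. The set $Z'$ is closed, because $\{h\in U:hF\subset Z\}$ is
compact. For $\pi$-almost every $m$ we have $\supp m\subset Z$, and hence
$\supp m\subset Z'$. So $\nu(Z')=1$ and $Z'=Z$.

The measures in $\sK$ satisfy (a) by \eqref{eq:average}. They satisfy (b) because a
non-zero real-analytic function on $Y$ has full support and $Y=\bigcup_{l\in L}lF$.
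Let $\sQ$ be the weak closure of the set of all $|\phi|^2dx$ with
$\phi\in\bigcup_\lambda\sH_\lambda$ and $\|\phi\|_{L^2}=1$. By \eqref{eq:seq},
Proposition~\ref{prop:joint} and the first paragraph, every element of $\sQ$ is
saturated. Finally, the measures in the statement lie in the closed convex hull of
the compact set $\sQ$.
\end{proof}

It remains to control the interaction between different $\sH_\lambda$ from above. We
adapt Bourgain's argument from \cite{J97}.

\begin{prop}\label{prop:ac}
Let $\|u_n\|_{L^2}=1$, and suppose that $\sA(u_n)dx\to\nu$ and
$\sum_\lambda|\Pi_\lambda u_n|^2dx\to\nu_0$ weakly. Then $\nu$ is absolutely continuous with
respect to $\nu_0$.
\end{prop}
\begin{proof}
For $S\subset\Gamma$ let $u^S=\sum_{\lambda+\rho\in S}\Pi_\lambda u$. Call $S$ good if every weak
limit point of $\sA(u_n^S)dx$ is absolutely continuous with respect to $\nu_0$. By
Cauchy--Schwarz, finite sets are good, and so are finite disjoint unions of good
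sets. We show by downward induction that all sets of level $j$ are good. The case
$j=0$ is the assertion.

Suppose this is known for level $j+1$. It suffices to consider a set $S$ as in
Lemma~\ref{lem:level}, so that $S_R$ is good for all $R$. Let
$\sA(u_n^S)dx\to\nu_S$ along a subsequence. After a further extraction,
\[
\sA(u_n^{S_R})dx\to\nu_R\quad\text{and}\quad\|u_n^{S_R}\|_{L^2}^2\to m_R
\qquad\text{for all }R\in\N .
\]
The sets $S_R$ increase with $R$, so $m_R$ is increasing and bounded. We have
\[
\|\sA(v)-\sA(v')\|_{L^1}\leq\bigl(\|v\|_{L^2}+\|v'\|_{L^2}\bigr)\|v-v'\|_{L^2},
\]
and therefore $\|\nu_R-\nu_{R'}\|\leq2|m_R-m_{R'}|^{1/2}$ in total variation. Thus $\nu_R$
converges in total variation to a measure $\nu_\infty$, which is absolutely continuous
with respect to $\nu_0$.

Let $a\geq0$ be $U$-finite. We expand $\int a\,\sA(u_n^S)$ as a sum over pairs
$(\lambda,\lambda')$. By (S4), only pairs with $|\lambda-\lambda'|\leq C_a$ contribute. Suppose that
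$\lambda\neq\lambda'$ and that one of $\lambda+\rho$, $\lambda'+\rho$ lies outside $S_R$. Then
\[
\bigl||\lambda+\rho|^2-|\lambda'+\rho|^2\bigr|\geq R-C_a ,
\]
and for $R>2C_a$ the time average produces a factor $O\bigl((TR)^{-1}\bigr)$. Each $\lambda$
occurs in boundedly many pairs. Hence
\[
\int_Ma\,\sA(u_n^S)\,dx\leq\int_Ma\,\sA(u_n^{S_R})\,dx
+\sum_\lambda\int_Ma|\Pi_\lambda u_n|^2dx+O_{a,T}(R^{-1}).
\]
Letting $n\to\infty$ and then $R\to\infty$, we obtain $\nu_S\leq\nu_\infty+\nu_0$. So $S$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}, (a) and (b)]
Along a subsequence, $\sum_\lambda|\Pi_\lambda u_n|^2dx$ converges weakly to some $\nu_0$, which
is saturated by Corollary~\ref{coro:diag}. Proposition~\ref{prop:ac} implies (a) and
$\supp\nu\subset\supp\nu_0$.

If $x\notin\supp\nu$, choose open sets with
$x\in\Omega'\subset\overline{\Omega'}\subset\Omega$ and $\nu(\overline\Omega)=0$. By
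Proposition~\ref{prop:key}, $\nu_0(\Omega')\ls\nu(\overline\Omega)=0$. Hence
$\supp\nu=\supp\nu_0$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, (i)$\Rightarrow$(ii)$\Rightarrow$(iii)$\Rightarrow$(iv)]
If \eqref{eq:obs} fails for some $T>0$, there are normalized $u_n$ with
$\int a\,\sA(u_n)\,dx\to0$. A weak limit point of $\sA(u_n)dx$ is a probability measure
supported in $\{a=0\}$. By Theorem~\ref{thm:limits}(b) this set contains a flat, which
contradicts (i). The other two implications are obvious.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:nls}]
The flats of $\S\times\S^2$ are the products of $\S$ with great circles, so $\Omega$ meets all
of them. By compactness there is a real function $\chi\in C_c^\infty(\Omega)$ such that
$a=\chi^2$ satisfies (i). By Theorem~\ref{thm:main}, the operator
\[
G=\int_0^Te^{-it\Delta}a\,e^{it\Delta}\,dt
\]
is invertible on $L^2$. Let $A=(1-\Delta)^{1/2}$. The commutator $[A,a]$ is bounded on
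$L^2$, so $AGA^{-1}=G+[A,G]A^{-1}$ is a compact perturbation of $G$. Thus $G$ is an
injective Fredholm operator of index zero on $H^1$, and hence invertible on $H^1$.

Let $\sI(f)(t)=\int_0^te^{i(t-t')\Delta}f(t')\,dt'$. We use the space $X^1$ of
\cite[Section~3]{HS15} on $[0,T]$, restricted to functions which are continuous in
$H^1$. Its norm controls the $C([0,T],H^1)$ norm, and it satisfies the standard linear
bound
\[
\|e^{it\Delta}u_0+\sI(f)\|_{X^1}\ls\|u_0\|_{H^1}+\|f\|_{L^1H^1}.
\]
By \cite[Proposition~3.4]{HS15},
\[
\|\sI(|u|^4u-|v|^4v)\|_{X^1}\ls\bigl(\|u\|_{X^1}^4+\|v\|_{X^1}^4\bigr)\|u-v\|_{X^1}.
\]
For $u\in X^1$ define
\[
g[u]=a\,e^{it\Delta}G^{-1}\Bigl(ie^{-iT\Delta}u_1-iu_0\mp e^{-iT\Delta}\sI(|u|^4u)(T)\Bigr)
\]
and $\Phi(u)=e^{it\Delta}u_0-i\,\sI\bigl(\pm|u|^4u+g[u]\bigr)$. Since
$\sI(ae^{it\Delta}\phi)(T)=e^{iT\Delta}G\phi$, we have $\Phi(u)(0)=u_0$ and $\Phi(u)(T)=u_1$. For
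small $u_0$ and $u_1$, the estimates above show that $\Phi$ is a contraction on a small
ball in $X^1$. Its fixed point is the desired solution.
\end{proof}

\begin{remark}
By a result of Anantharaman--L\'eautaud \cite[Theorem~2.3]{AL14}, the estimate
\eqref{eq:obs} implies a decay rate for the damped wave equation
$\partial_t^2v-\Delta v+a\,\partial_tv=0$. Hence, under condition (i), the energy of solutions
with data in $H^2\times H^1$ is $O(t^{-1})$.
\end{remark}

\section{On the necessity of the condition on flats}\label{sect:nec}

Let $\sigma=\varpi_1+\dots+\varpi_q$, and let $N$ be the order of the deck group of the
covering $U/K\to M$. Deck transformations commute with $U$, so they act on $\sH_\sigma$ by
$N$-th roots of unity. Therefore
\[
b_n=f_\sigma^{Nn}\big/\|f_\sigma^{Nn}\|_{L^2}\in\sH_{Nn\sigma}
\]
and all its translates descend to eigenfunctions on $M$. We may thus continue to
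work on $U/K$. By Lemma~\ref{lem:beam},
\begin{equation}\label{eq:conc}
|hb_n|^2dx\to h_*m_F\qquad(h\in U).
\end{equation}

If $a$ vanishes on a flat $hF$, then $\int a|hb_n|^2\,dx\to0$. This proves
(iv)$\Rightarrow$(i) and completes the proof of Theorem~\ref{thm:main}. The failure is
strong if $hF$ misses the closure of an open set $\Omega$. Then $|hf_\sigma|$ is bounded by a
constant less than one on $\Omega$, while $\|f_\sigma^n\|_{L^2}^{1/n}\to1$. Hence
$\|hb_n\|_{L^2(\Omega)}\ls e^{-cn}$ for some $c>0$.

Finally, let $Z$ be a non-empty closed union of flats. Choose finitely or countably
many distinct flats $h_jF\subset Z$ whose union is dense in $Z$. Choose $c_j>0$ with
$\sum_jc_j<\infty$ and $\sum_jc_j^2=1$, and consider the eigenfunctions
\[
u_n=\sum_jc_j\,h_jb_n .
\]
The flat $h_kF$ is the zero set of the real-analytic function $1-|h_kf_\sigma|^2$. For
$j\neq k$ this function does not vanish identically on $h_jF$. Hence the measures
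$(h_j)_*m_F$ and $(h_k)_*m_F$ are mutually singular. By \eqref{eq:conc} and
Cauchy--Schwarz, $\int|h_jb_n||h_kb_n|\,dx\to0$. It follows that $\|u_n\|_{L^2}\to1$ and
\[
\sA(u_n)\,dx=|u_n|^2dx\to\sum_jc_j^2\,(h_j)_*m_F .
\]
The support of this measure is $Z$, which completes the proof of
Theorem~\ref{thm:limits}.

\end{document}
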